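\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title[Collapsed Ricci flows and singular fibres]
{Collapsed Ricci Flows and the K\"ahler-Ricci Flow near Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove structure theorems for Ricci flows on closed $n$-manifolds which need no non-collapsing assumption. If the scalar curvature is small at one point, then the flow seen from that point is close to a static $\RCD(0,n)$ space. With no curvature assumption at all, the average number of dyadic scales at which a Ricci flow fails to look like some $\R^k$ is bounded in terms of $n$ and the accuracy. If the scalar curvature is bounded, then all small balls are close to $\RCD(0,n)$ balls, and a distance $r$ persists for a time of order $r$ rather than $r^2$. Consequently, every blow-up limit of the K\"ahler-Ricci flow on a manifold with semi-ample canonical bundle is an $\RCD(0,n)$ space, at any scale and at any point, singular fibres included.
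\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold with semi-ample canonical bundle, and let $\omega_t$ solve the normalized K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\partial_t\omega_t=-\Ric(\omega_t)-\omega_t,\qquad t\in[0,\infty).
\end{equation}
Unless $X$ is of general type, the flow collapses the Calabi-Yau fibres of the pluricanonical map. Fong and Zhang \cite{FZ} showed that the smooth fibres shrink at the rate $e^{-t/2}$, and they ended their paper by asking for global control of the geometry. The scalar curvature is bounded on all of $X$ by Song-Tian \cite{ST3}. But the Cheeger-Colding theory requires a lower bound on the Ricci curvature, which is not known in general near the singular fibres, and its Ricci flow counterpart requires a lower bound on the entropy, which fails here.

We remove this obstacle for arbitrary Ricci flows. Throughout, $\partial_tg_t=-2\Ric$ is a Ricci flow on a closed connected manifold $M$ of \emph{real} dimension $n$, with distance $d_t$ and scalar curvature $R$. For $s<t$ we write $\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$ for the conjugate heat kernel measure based at $(x,t)$. The class $\RCD(0,n)$ consists of the metric measure spaces $(Z,d,\m)$ with non-negative Ricci curvature and dimension at most $n$ in the synthetic Riemannian sense; a point is allowed. The heat kernel of such a space is denoted by $p_\tau$. Our main result is the following.

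\begin{theorem}\label{main}
Let $(M_i,g^i_t)$, $t\in[-T_i,0]$, be $n$-dimensional Ricci flows with $T_i\to\infty$, and let $x_i\in M_i$ satisfy $\limsup R(x_i,0)\le0$. Put $\nu^i_t=\nu_{x_i,0;t}$. After passing to a subsequence, there is a pointed $\RCD(0,n)$ space $(Z,d,\m,o)$ such that for every $t<0$
\[
(M_i,d^i_t,\nu^i_t)\longrightarrow\big(Z,d,p_{|t|}(o,\cdot)\,\m\big)
\]
in the Gromov-Prokhorov sense. Moreover, $d^i_s-d^i_t\to0$ in $\nu^i_t\otimes\nu^i_t$-measure for all $s,t<0$.
\end{theorem}

After rescaling, the hypothesis holds at most points of any Ricci flow. This leads to a statement with no geometric assumption. Call $(x,t)$ \textbf{$\epsilon$-Euclidean at scale $r$} if $(M,r^{-1}d_{t-r^2},\nu_{x,t;t-r^2})$ has Gromov-Prokhorov distance less than $\epsilon$ from $(\R^k,(4\pi)^{-k/2}e^{-|z|^2/4}dz)$ for some $0\le k\le n$. Let $N_\epsilon(x,t)$ be the number of integers $j\ge1$ for which $(x,t)$ is not $\epsilon$-Euclidean at scale $2^{-j}$.

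\begin{theorem}\label{euclid}
For every $n$-dimensional Ricci flow on $[-2,0]$, every $x_0\in M$ and every $\epsilon>0$,
\[
\int_{-1}^0\int_MN_\epsilon(x,t)\,d\nu_{x_0,0;t}(x)\,dt\le C(n,\epsilon).
\]
\end{theorem}

When the scalar curvature is bounded, we obtain conclusions at every point.

\begin{theorem}\label{bounded}
Let $(M,g_t)$, $t\in[-2,0]$, be an $n$-dimensional Ricci flow with $|R|\le1$, and let $s,t\in[-1,0]$.
\begin{enumerate}[(a)]
\item For $0<\alpha<\frac12$, the truncated distances $\bar d_t=\min\{d_t,1\}$ satisfy
\[
|\bar d_t^{\,\alpha}-\bar d_s^{\,\alpha}|\le C(n,\alpha)\,|t-s|^\alpha .
\]
\item For $x\in M$ and $0<r\le r_0(n,\epsilon)$, the space $(M,r^{-1}d_t,dg_t/\Vol_tB_t(x,r),x)$ is $\epsilon$-close to an $\RCD(0,n)$ space in the pointed measured Gromov-Hausdorff sense.
\end{enumerate}
\end{theorem}

The non-collapsed analogues of these theorems are known, with stronger regularity. Bamler's compactness theory \cite{B2} produces limits of arbitrary Ricci flows. Under a lower entropy bound, he shows in \cite{B3} that the limits are smooth off a set of codimension four, and are static and Ricci-flat when the scalar curvature tends to zero. For bounded scalar curvature see also \cite{B0,CW}. In that setting Bamler-Zhang \cite{BZ} proved that a distance $r$ stays comparable to itself for a time $cr^2$, where $c$ depends on the entropy. Theorem \ref{bounded}(a) gives the time $c(n)r$, so it adds something in the non-collapsed case as well.

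Without an entropy bound, the closest earlier results we know are the Li-Yau inequality of Zhang-Zhu \cite{ZZ} and the volume estimates of Tian-Zhang \cite{TZ}, Bamler \cite{B1} and Jian-Song \cite{JS}. These give volume doubling under a scalar curvature bound, but they do not identify the limits. Theorem \ref{euclid} is a quantitative Ricci flow version of the almost everywhere Euclidean property proved by Cheeger-Colding \cite{CC} for Ricci limits and by Mondino-Naber \cite{MN} for $\RCD$ spaces.

For the flow \eqref{KRF}, the limit predicted by Song-Tian \cite{ST1,ST2} is now understood. Away from the singular fibres the convergence is smooth with bounded Ricci curvature, by Hein-Lee-Tosatti \cite{HLT} following \cite{FZ,TWY}. Global Gromov-Hausdorff convergence was proved by Lee-Tosatti-Zhang \cite{LTZ}. The first result does not see the singular fibres, and the second does not see scales tending to zero. Theorem \ref{bounded} covers both.

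\begin{corollary}\label{kahler}
Let $K_X$ be semi-ample, $n=\dim_\R X$, and let $\omega_t$ solve \eqref{KRF}. For each $\epsilon>0$ there is $r_0>0$ such that for all $x\in X$, $t\ge1$ and $r\le r_0$:
\begin{enumerate}[(i)]
\item $(X,r^{-2}\omega_t,x)$ with its normalized volume measure is $\epsilon$-close to an $\RCD(0,n)$ space;
\item $r^{-n}\Vol_tB_t(x,r)\le(1+\epsilon)\,r_1^{-n}\Vol_tB_t(x,r_1)$ for $\epsilon r\le r_1\le r$;
\item if $d_t(x,y)=r$ and $|s-t|\le r_0r$, then $|d_s(x,y)-r|\le\epsilon r$.
\end{enumerate}
In particular, for any $x_i\in X$, $t_i\to\infty$ and $\lambda_i\to\infty$, such as the fibre scale $\lambda_i=e^{t_i}$, the spaces $(X,\lambda_i\omega_{t_i},x_i)$ subconverge to an $\RCD(0,n)$ space.
\end{corollary}

The main new ingredient is Proposition \ref{key}. It says that the scalar curvature at a single point controls, in total variation, the rate at which the heat kernel based at that point changes under time translation. In a limit, the heat operators of the flow then form a semigroup, and we recover the space from this semigroup. The last step follows the approach of Ambrosio-Gigli-Savar\'e \cite{AGS2} to Dirichlet forms. Dimensional gradient estimates along super Ricci flows are due to Kopfer-Sturm \cite{KS}.

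\section{Some Estimates on Heat Kernels}

Write $\square=\partial_t-\Delta$ and
\[
P_{s,t}\phi(x)=\int\phi\,d\nu_{x,t;s},\qquad V_{s,t}\phi=P_{s,t}(\phi^2)-(P_{s,t}\phi)^2 .
\]
A conjugate heat flow is a family of probability measures $\mu_t=u\,dg_t$ with $\partial_tu=-\Delta u+Ru$. It satisfies $\frac d{dt}\int w\,d\mu_t=\int\square w\,d\mu_t$. We regard measures at different times as measures on the same manifold $M$, and $\|\cdot\|$ is the norm on measures dual to the supremum norm.

\medskip
\noindent{\bf Convention:} in this section $C$ depends only on $n$. We fix $\kappa\ge0$ such that $R\ge-\kappa$ on the time interval considered, and put $\rho=R+\kappa\ge0$. Recall that $R\ge-n/2T$ once the flow has existed for time $T$.
\medskip

Since $\square\rho=2|\Ric|^2$, we have
\begin{equation}\label{rho}
P_{s,t}\rho_s+2\int_s^tP_{r,t}|\Ric|^2\,dr=\rho_t .
\end{equation}
If $\square v=0$, then $\square v^2=-2|\nabla v|^2$, $\square|\nabla v|^2=-2|\nabla^2v|^2$ and $\square\Delta v=2\langle\Ric,\nabla^2v\rangle$. So $\Lambda(r)=P_{r,t}(v_r^2)(x)$ satisfies
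\begin{equation}\label{convex}
\Lambda'=-2P_{r,t}|\nabla v|^2,\qquad\Lambda''=4P_{r,t}|\nabla^2v|^2\ge\tfrac4n(P_{r,t}\Delta v_r)^2 .
\end{equation}
Convexity of $\Lambda$ gives the Poincar\'e inequality of Hein-Naber \cite{HN} and its reverse:
\begin{equation}\label{poincare}
|\nabla P_{s,t}\phi|^2\le\frac{V_{s,t}\phi}{2(t-s)}\le P_{s,t}|\nabla\phi|^2 .
\end{equation}
We quote three further facts, valid on every Ricci flow. Here $\tau=t-s$.
\begin{enumerate}[(F1)]
\item (Q. Zhang \cite{Zh}.) If $0\le\phi\le1$ is not almost everywhere zero, then $\sqrt{-\log P_{s,t}\phi}$ is $(4\tau)^{-1/2}$-Lipschitz for $g_t$.
\item (The log-Sobolev inequality of \cite{HN} with Herbst's argument.) If $\phi$ is $1$-Lipschitz for $g_s$, then $P_{s,t}e^{\lambda\phi}\le\exp(\lambda P_{s,t}\phi+\lambda^2\tau)$ for all $\lambda\in\R$.
\item (Bamler \cite[Sections 3 and 4]{B1}.) For $\nu=\nu_{x,t;s}$ we have $\iint d_s^2\,d\nu\,d\nu\le C\tau$ and $\int|\nabla_x\log K(x,t;\cdot,s)|^4d\nu\le C\tau^{-2}$.
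\end{enumerate}

The first lemma collects consequences of Perelman's computations \cite{P}. Part (a) is the Harnack inequality of X. Cao \cite{Ca} and Kuang-Zhang \cite{KZ}.

\begin{lemma}\label{conj}
Let $\mu_r=u\,dg_r=e^{-f}dg_r$ be a conjugate heat flow on $[a,t)$, and put $\tau=t-r$.
\begin{enumerate}[(a)]
\item The measure $\tau^ne^{\kappa\tau}\mu_r$ is non-decreasing in $\tau$, and $\|\partial_r\mu_r\|\le2(\kappa+n/\tau)$.
\item $\int(R+|\nabla f|^2)\,d\mu_r\le n/2\tau$.
\item $\int_a^b\int\big(|\Ric|^2+(\Delta u/u)^2\big)d\mu_r\,dr\le C\big(\kappa+(t-b)^{-1}\big)$ for $a<b<t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w=2\Delta f-|\nabla f|^2+R$ satisfies
\[
(\partial_\tau-\Delta+2\nabla f\cdot\nabla)w=-2|\Ric+\nabla^2f|^2\le-\tfrac2n(R+\Delta f)^2 ,
\]
and $2(R+\Delta f)=w+R+|\nabla f|^2\ge w-\kappa$. The maximum principle gives $w\le\kappa+2n/\tau$. Hence
\[
\partial_\tau\mu=\frac{\Delta u}u\,\mu=\tfrac12(|\nabla f|^2+R-w)\,\mu\ge-(\kappa+n/\tau)\,\mu .
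\]
As $\partial_\tau\mu$ has total mass zero, (a) follows.

The integral $\mathcal F(r)$ in (b) satisfies $\mathcal F'=2\int|\Ric+\nabla^2f|^2d\mu\ge\frac2n\mathcal F^2$, which gives (b). Both $\mathcal F$ and $\int R\,d\mu$ lie in $[-\kappa,n/2\tau]$. Integrating their derivatives bounds the space-time integrals of $|\Ric+\nabla^2f|^2$ and $|\Ric|^2$, hence that of $|\nabla^2f|^2$. Finally,
\[
\int|\nabla f|^4d\mu=\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)d\mu
\]
implies $\int|\nabla f|^4d\mu\le C\int|\nabla^2f|^2d\mu$. Since $\Delta u/u=|\nabla f|^2-\Delta f$, this proves (c).
\end{proof}

The next lemma adapts a maximum principle argument of \cite{BZ}.

\begin{lemma}\label{drift}
If $\phi$ is $1$-Lipschitz for $g_s$, then
\[
|P_{s,t}\phi-\phi|(x)\le\sqrt{t-s}\,\Big(2n+2+\int_s^t\rho(x,r)\,dr\Big).
\]
\end{lemma}

\begin{proof}
Let $v_r=P_{s,r}\phi$, so that $|\nabla v|\le1$. For a constant $\lambda>0$ put $Q=\pm\Delta v+\lambda(|\nabla v|^2-1)-\rho/\lambda$. Then $Q\le\pm\Delta v$, and
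\[
\square Q\le2|\Ric||\nabla^2v|-2\lambda|\nabla^2v|^2-2\lambda^{-1}|\Ric|^2\le-\lambda|\nabla^2v|^2\le-\tfrac\lambda nQ_+^2 .
\]
So $Q\le n/(\lambda(r-s))$ at time $r$. Taking $\lambda=(r-s)^{-1/2}$ gives $|\partial_rv|\le(n+1)(r-s)^{-1/2}+(r-s)^{1/2}\rho$. Now integrate in $r$.
\end{proof}

We come to the key estimate. Its right hand side involves the curvature at one point only.

\begin{proposition}\label{key}
Let the flow be defined on $[t-\tau,t]$ with $\kappa\tau\le1$, and let $x\in M$. There is a function $e\ge0$ on $[t-\tau,t)$ with
\[
\int_{t-\tau}^te(s)\,ds\le C\big(\sqrt{\tau\rho}+\tau\rho\big)(x,t)
\]
such that for every smooth $\phi$ with $|\phi|\le1$ and all $r\in[s,t]$,
\begin{equation}\label{commute}
\big|P_{r,t}\Delta_{g_r}P_{s,r}\phi-P_{s,t}\Delta_{g_s}\phi\big|(x)\le e(s).
\end{equation}
In particular,
\begin{equation}\label{shift}
\int_0^\tau\Big\|\frac{\partial}{\partial t}\,\nu_{x,t;t-\sigma}\Big\|\,d\sigma\le C\big(\sqrt{\tau\rho}+\tau\rho\big)(x,t).
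\end{equation}
\end{proposition}

\begin{proof}
Write $\rho_0=\rho(x,t)$, $\nu_r=\nu_{x,t;r}=e^{-f}dg_r$ and $a(r)^2=\int|\Ric|^2d\nu_r$. By \eqref{rho} we have $\int\rho\,d\nu_r\le\rho_0$ and $\int a^2dr\le\rho_0/2$. Let $v_r=P_{s,r}\phi$. By \eqref{poincare}, $|\nabla v|^2\le1/(2(r-s))$. We must bound the change of $\int\Delta v\,d\nu_r$, whose derivative is $2\int\langle\Ric,\nabla^2v\rangle d\nu_r$. Put $s'=(s+t)/2$.

On $[s',t]$ we have $2\iint|\nabla^2v|^2d\nu_r\,dr\le\sup|\nabla v_{s'}|^2\le(t-s)^{-1}$. By the Cauchy-Schwarz inequality, the change over any subinterval of $[s',t]$ is at most $\sqrt{\rho_0/(t-s)}$.

On $[s,s']$ we integrate by parts. The contracted Bianchi identity and the equation for $\rho$ give
\begin{align*}
\frac d{dr}\int\Delta v\,d\nu_r&=\int\big(2\Ric(\nabla v,\nabla f)-\nabla R\cdot\nabla v\big)d\nu_r,\\
\frac12\frac d{dr}\int\rho v\,d\nu_r&=\int\big(|\Ric|^2v-\nabla R\cdot\nabla v\big)d\nu_r .
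\end{align*}
The terms with $\nabla R$ cancel in the difference. By Lemma \ref{conj}(b), $\int|\nabla f|^2d\nu_r\le C/(t-r)$. Thus
\[
\Big|\frac d{dr}\int\big(\Delta v-\tfrac12\rho v\big)d\nu_r\Big|\le a(r)^2+\frac{Ca(r)}{\sqrt{(r-s)(t-r)}} ,
\]
and \eqref{commute} holds with
\[
e(s)=\tfrac32\rho_0+\sqrt{\frac{\rho_0}{t-s}}+C\int_s^{s'}\frac{a(r)\,dr}{\sqrt{(r-s)(t-r)}} .
\]
Integrate the last term in $s$ first. For fixed $r$ the variable $s$ lies in $[2r-t,r]$, so the result is at most $2C\int a\,dr\le2C\sqrt{\tau\rho_0}$. This proves the bound on $\int e\,ds$.

Finally, $\partial_t(P_{t-\sigma,t}\phi)=\Delta P_{t-\sigma,t}\phi-P_{t-\sigma,t}\Delta\phi$. So \eqref{shift} follows from the case $r=t$ of \eqref{commute}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We use the following characterization due to Erbar-Kuwada-Sturm \cite[Theorem 7]{EKS}. Let $(Z,d)$ be complete and separable, and let $\m$ be a Borel measure of full support with $\int e^{-cd(z,\cdot)^2}d\m<\infty$ for some $c$ and $z$. Then $(Z,d,\m)$ is $\RCD(0,n)$ if three conditions hold. The Cheeger energy $\Ch$ is quadratic. Every $\phi\in W^{1,2}$ with $|\nabla\phi|\le1$ has a $1$-Lipschitz representative. The heat semigroup $T_\tau$ satisfies
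\begin{equation}\label{BL}
|\nabla T_\tau\phi|^2+\tfrac{2\tau}n(\Delta T_\tau\phi)^2\le T_\tau|\nabla\phi|^2\qquad\text{for }\phi\in W^{1,2}.
\end{equation}

Restrict the flows to $[-T_i/2,0]$ and take $\kappa_i=n/T_i$. Then $\rho(x_i,0)\to0$, so by \eqref{rho}
\begin{equation}\label{small}
\sup_t\int\rho\,d\nu^i_t\to0 .
\end{equation}

To compare different times before a limit space is available, we work on an ultraproduct. Fix a non-principal ultrafilter, and take all limits along it. Let $\Omega$ be the ultraproduct of the sets $M_i$, with the $\sigma$-algebra generated by ultraproducts of Borel sets. We use the standard properties of Loeb measures \cite{Lo}. Borel measures $\mu^i$ of bounded mass define a measure $\mu$ on $\Omega$. Uniformly bounded Borel functions $\phi_i$ define a function $\phi=\lim\phi_i$, and $\int\phi\,d\mu=\lim\int\phi_i\,d\mu^i$. Every element of $L^\infty(\mu)$ arises in this way. If $\theta_i\mu^i$ has bounded mass, then $(\lim\theta_i)\mu$ is the absolutely continuous part of its limit.

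Let $\nu_t$ be the limit of $\nu_t^i$, and let $d_t=\lim d_t^i$. A point $y=(y_i)\in\Omega$ is \emph{finite at time $t$} if $\lim\int d^i_t(y_i,\cdot)\,d\nu^i_t<\infty$. By (F3), this holds for $\nu_t$-almost every $y$.

\begin{lemma}\label{positive}
If $y$ is finite at time $t<0$ and $s<t$, then the limit of $\nu_{y_i,t;s}$ has the same null sets as $\nu_s$.
\end{lemma}

\begin{proof}
Let $0\le\phi_i\le1$. By (F1) the functions $w_i=\sqrt{-\log P_{s,t}\phi_i}$ are uniformly Lipschitz. So $w_i(y_i)\to\infty$ if and only if $w_i\to\infty$ in $\nu^i_t$-measure. The latter means that $\int\phi_i\,d\nu^i_s=\int P_{s,t}\phi_i\,d\nu^i_t\to0$.
\end{proof}

\begin{lemma}\label{semigroup}
The measures $\nu_t$, $t<0$, all have the same null sets. For $s<t<0$ we have $\lim\int_s^t\rho(y_i,r)\,dr=0$ for almost every $y$. The formula
\[
T_{t-s}(\lim\phi_i)=\lim P_{s,t}\phi_i\qquad(s<t<0)
\]
defines a semigroup of positive operators on $L^\infty(\Omega)$, with $T_\tau1=1$ and $\int T_\tau\phi\,d\nu_t=\int\phi\,d\nu_{t-\tau}$.
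\end{lemma}

\begin{proof}
Fix $s<t<0$ and $h>0$. By Lemma \ref{conj}(a), $\nu^i_t\le A\nu^i_r$ for $r\in[t-h,t]$, with $A$ independent of $i$. So \eqref{small} gives $\int\int_{t-h}^t\rho\,dr\,d\nu^i_t\to0$. Integrating \eqref{shift} over $[t-h,t]$, we see that the functions
\[
\sigma\mapsto\int\big\|\nu_{y,t;t-\sigma}-\nu_{y,t-h;t-h-\sigma}\big\|\,d\nu^i_t(y)
\]
tend to zero in $L^1_{\rm loc}$. They are locally uniformly Lipschitz on $(0,\infty)$ by Lemma \ref{conj}(a). Therefore
\begin{equation}\label{homog}
\int\big\|\nu_{y,t;s}-\nu_{y,t-h;s-h}\big\|\,d\nu^i_t(y)\to0 .
\end{equation}
Since $\nu_t\le A\nu_{t-h}$, there is a point $y\in\Omega$ which is finite at both times $t$ and $t-h$, and along which the integrand tends to zero. By Lemma \ref{positive}, $\nu_s$ and $\nu_{s-h}$ have the same null sets. As $s<0$ and $h>0$ are arbitrary, the first two claims follow.

The operator is well defined because $\int|P_{s,t}\phi_i|\,d\nu^i_t\le\int|\phi_i|\,d\nu^i_s$. By \eqref{homog} it depends only on $t-s$. The remaining properties are inherited from $P_{s,t}$.
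\end{proof}

Put $V_\tau\phi=T_\tau(\phi^2)-(T_\tau\phi)^2$. We now construct the limit space. The pointwise Lipschitz constant is denoted by $\lip$.

\begin{lemma}\label{space}
There are a complete separable metric space $(Z,d)$ and a measurable map $\pi:\Omega\to Z$ with the following properties for each $t<0$. The measure $\pi_*\nu_t$ has full support, $d_t(y,y')=d(\pi y,\pi y')$ for $y,y'$ in a set $\Omega_t$ of full measure, and $(M_i,d^i_t,\nu^i_t)\to(Z,d,\pi_*\nu_t)$. Regarding functions on $Z$ as functions on $\Omega$, we also have:
\begin{enumerate}[(a)]
\item If $\phi$ is bounded and $1$-Lipschitz on $Z$, then $V_\tau\phi\le2\tau$, $|T_\tau\phi-\phi|\le(2n+2)\sqrt\tau$, and $T_\tau e^{\lambda\phi}\le\exp(\lambda T_\tau\phi+\lambda^2\tau)$.
\item If $\phi=\lim\phi_i\in L^\infty(\Omega)$, then $T_\tau\phi$ is a Lipschitz function on $Z$, and $T_\tau\phi(\pi y)=\lim P_{t-\tau,t}\phi_i(y_i)$ for every $y\in\Omega_t$.
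\item If $\phi\in L^\infty(\Omega)$, then $(\lip\,T_{2\tau}\phi)^2\le T_\tau V_\tau\phi/2\tau$. If moreover $V_\tau\phi\le2\tau$, then $T_{2\tau}\phi$ is $1$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
We first build a space $Z_t$ for each $t$. Fix $\epsilon\in(0,\frac12)$. By (F3), if $t'\in(t,0)$ is close to $t$, then each $\nu_{y,t';t}$ gives mass at least $1-\epsilon$ to some $g^i_t$-ball $B_y$ of radius $\epsilon$. By (F3) again, there are sets $G_i$ of bounded $g^i_{t'}$-diameter with $\nu^i_{t'}(G_i)\ge1-\epsilon$. Applying (F1) to the indicator function of $B_y$ gives $\nu^i_t(B_y)\ge b>0$ for $y\in G_i$, with $b$ independent of $i$. So a maximal disjoint family of these balls has at most $1/b$ members. The tripled balls contain every $B_y$ with $y\in G_i$, so they carry $\nu^i_t$-mass at least $(1-\epsilon)^2$.

Let $\epsilon=2^{-j}\to0$. It follows that almost every point of $\Omega$ projects into a closed separable subset of the metric ultraproduct $\Omega/\{d_t=0\}$. Let $\pi_t$ be the projection, let $Z_t$ be the support of $(\pi_t)_*\nu_t$, and let $\Omega_t$ consist of the points of $\pi_t^{-1}(Z_t)$ which are finite at time $t$. The same finite covers give $(M_i,d^i_t,\nu^i_t)\to(Z_t,d_t,(\pi_t)_*\nu_t)$.

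A bounded $1$-Lipschitz function on $Z_t$ is a countable infimum of truncated functions of the form $a+d_t(z,\cdot)$. By a diagonal argument, it is almost everywhere the limit of uniformly bounded functions which are $1$-Lipschitz for $g^i_t$. So (a) holds on $Z_t$ for $\tau<|t|$, by \eqref{poincare}, Lemmas \ref{drift} and \ref{semigroup}, and (F2).

Property (b) holds on $Z_t$ because the functions $P_{t-\tau,t}\phi_i$ are uniformly Lipschitz. For (c), \eqref{poincare} gives
\[
|\nabla P_{t-2\tau,t}\phi_i|^2\le P_{t-\tau,t}\psi_i,\qquad\psi_i=\frac{V_{t-2\tau,t-\tau}\phi_i}{2\tau}.
\]
The right hand side is uniformly Lipschitz, which yields the first claim of (c). If $V_\tau\phi\le2\tau$, then $\lim(\psi_i-1)_+=0$ almost everywhere. By Lemma \ref{positive}, $\lim P_{t-\tau,t}\psi_i(y_i)\le1$ at \emph{every} $y$ which is finite at time $t$. Points on minimizing geodesics between finite points are finite, so the second claim follows.

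Now let $s,t<0$ be in either order, and let $\phi$ be bounded and $1$-Lipschitz on $Z_s$. By (a) on $Z_s$ and (c) on $Z_t$, the functions $T_{2\tau}\phi$ are $1$-Lipschitz on $Z_t$ for small $\tau$, and they tend to $\phi$ in $L^\infty(\Omega)$. Applying this to countably many truncated distance functions gives $d_s\le d_t$ on a set of full measure. By symmetry $d_s=d_t$ on such a set. So all $Z_t$ are isometric to one space $Z$, compatibly with the maps $\pi_t$ up to null sets, which we remove from $\Omega_t$. Taking $|t|>\tau$ gives (a) for all $\tau$.
\end{proof}

Next we construct the measure. Write $\nu^i_{-1}=e^{-f_i}dg^i_{-1}$ and $c_i=\int f_i\,d\nu^i_{-1}$. By \eqref{poincare} and Lemma \ref{conj}(b), the variance of $f_i$ is bounded, so $F=\lim(f_i-c_i)$ is finite almost everywhere. Put
\[
\m^i_t=e^{-c_i}dg^i_t,\qquad\m=e^F\nu_{-1}.
\]
Since $\partial_tdg=-R\,dg$, Lemma \ref{semigroup} gives $\lim d\m^i_s/d\m^i_t=1$ almost everywhere. Hence $\lim d\m^i_t/d\nu^i_t=d\m/d\nu_t$ for every $t<0$. So for $\phi=\lim\phi_i$ with $\phi_i\ge0$,
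\begin{equation}\label{fatou}
\int\phi\,d\m\le\lim\int\phi_i\,d\m^i_t,\quad\text{with equality if }\phi_i\m^i_t\le A\nu^i_t\text{ for some }A.
\end{equation}
We also write $\m$ and $\nu_t$ for the push-forwards to $Z$.

\begin{lemma}\label{symmetric}
If $y$ is finite at time $-1$, then
\begin{equation}\label{growth}
\lim\int e^{-d^i_{-1}(y_i,\cdot)^2/2}\,d\m^i_{-1}<\infty .
\end{equation}
Hence $\int e^{-d(z,\cdot)^2/2}d\m<\infty$ for $z\in Z$. The operators $T_\tau$ form a strongly continuous semigroup of self-adjoint contractions on $L^2(Z,\m)$, and they preserve $\m$-integrals.
\end{lemma}

\begin{proof}
A solution $v\ge0$ of the heat equation satisfies $\frac d{dt}\int v\,d\m^i_t\le\kappa_i\int v\,d\m^i_t$. Start it at time $-2$ from $\min\{1,d\nu^i_{-2}/d\m^i_{-2}\}$. By Lemma \ref{positive} and (F1), $v_{-1}\ge c\,e^{-d^i_{-1}(y_i,\cdot)^2/2}$ with $c>0$. This proves \eqref{growth}. The same differential inequality, \eqref{fatou} and monotone convergence give $\int T_\tau\phi\,d\m\le\int\phi\,d\m$ for $\phi\ge0$. So $T_\tau$ is a contraction on $L^2(\Omega,\m)$. It is strongly continuous on $L^2(Z,\m)$, by Lemma \ref{space}(a) and the density of Lipschitz functions with bounded support.

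Let $T_\tau^*$ be the adjoint on $L^2(\Omega,\m)$. Take bounded $\phi,\psi\ge0$ on $\Omega$, supported where $F$ is bounded, and put
\[
G(\alpha,\beta)=\langle T_\alpha^*\phi,T^*_\beta\psi\rangle,\qquad\alpha,\beta>0 .
\]
We claim that $G$ depends only on $\alpha+\beta$. Fix times $c,c'\le-1$ and $a<b<\min\{c,c'\}$. Below, $A$ denotes constants independent of $i$. By Lemma \ref{conj}(a) we have $\phi\,\m\le A\nu_c$. So we may choose representatives with $0\le\phi_i\le A$ and $\phi_i\m^i_c\le A\nu^i_c$. Let $u_i$ solve the conjugate heat equation with $u_i(c)=\phi_i$. On $[a,c]$ we have $u_i\le A$ and $u_i\m^i_t\le A\nu^i_t$. By duality and \eqref{fatou}, $\lim u_i(t)=T^*_{c-t}\phi$. Define $w_i$ in the same way from $\psi$ and $c'$.

Put $J=(d\m^i_t/d\m^i_{-1})^{1/2}$, and consider the curves $U_i=u_iJ$ and $W_i=w_iJ$ in $L^2(\m^i_{-1})$. We have $\dot U_i=(-\Delta u_i+\frac12Ru_i)J$, and likewise for $W_i$. Therefore
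\begin{equation}\label{area}
\langle\dot U_i,W_i\rangle=\langle U_i,\dot W_i\rangle,\qquad\int_a^b\big(\|\dot U_i\|_{L^2}^2+\|\dot W_i\|_{L^2}^2\big)dt\le A,
\end{equation}
where the bound comes from Lemma \ref{conj}(c). For a partition $\{t_j\}$ of $[a,b]$ with mesh $\eta$, it follows that
\[
\Big|\sum_j\big(\langle U_i(t_{j+1})-U_i(t_j),W_i(t_j)\rangle-\langle U_i(t_j),W_i(t_{j+1})-W_i(t_j)\rangle\big)\Big|\le A\eta .
\]
Inner products of the curves at any two fixed times converge, because the measures being integrated are dominated by $A\nu^i_a$. So the limit curves $U=T^*_{c-t}\phi$ and $W=T^*_{c'-t}\psi$ are of class $H^1$ on $[a,b]$. Letting $\eta\to0$ gives $\int_a^b(\langle\dot U,W\rangle-\langle U,\dot W\rangle)\,dt=0$. Thus $G\in W^{1,2}_{\rm loc}$, and $\partial_\alpha G-\partial_\beta G$ has zero integral over every segment of slope one. This proves the claim.

By density, $G(\alpha,\beta)=G(\beta,\alpha)$ for all $\phi,\psi\in L^2(\Omega,\m)$. If $\psi\in L^2(Z,\m)$, then $\|T^*_\beta\psi-\psi\|_{L^2}^2\le2\langle\psi,\psi-T_\beta\psi\rangle\to0$ as $\beta\to0$. Hence $\langle T_\alpha^*\phi,\psi\rangle=\langle\phi,T_\alpha^*\psi\rangle$ on $L^2(Z,\m)$, which is self-adjointness. Together with $T_\tau1=1$, it implies that integrals are preserved.
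\end{proof}

\begin{lemma}\label{cheeger}
The Dirichlet form $\mathcal E$ of $T_\tau$ equals $2\Ch$. In particular, $\Ch$ is quadratic and $T_\tau$ is the heat semigroup of $(Z,d,\m)$.
\end{lemma}

\begin{proof}
By the spectral theorem, $\frac1{2\tau}\int V_\tau\phi\,d\m$ increases to $\mathcal E(\phi)$ as $\tau\downarrow0$. For bounded $\phi\in L^2$, Lemma \ref{space}(c) gives $\int(\lip\,T_{2\tau}\phi)^2d\m\le\mathcal E(\phi)$. Letting $\tau\to0$, and then using truncation, we get $2\Ch\le\mathcal E$.

For the converse, apply Lemma \ref{space}(a) to $\min\{d(z,\cdot),r\}$ with $\lambda=\tau^{-1/2}$. This gives
\begin{equation}\label{tail}
T_\tau1_{Z\setminus B(z,r)}(z)\le C(n)e^{-r/\sqrt\tau}.
\end{equation}
Let $\phi$ be Lipschitz with bounded support, and let $L(z,r)$ be its Lipschitz constant on $B(z,r)$. Extend $\phi|_{B(z,r)}$ to a bounded function on $Z$ with the same constant. Then Lemma \ref{space}(a) and \eqref{tail} give $\limsup_{\tau\to0}V_\tau\phi(z)/2\tau\le L(z,r)^2$. Also, $V_\tau\phi/2\tau$ is uniformly bounded. If $B$ is the $1$-neighbourhood of the support of $\phi$, then by symmetry and \eqref{tail}
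\[
\int_{Z\setminus B}V_\tau\phi\,d\m\le\int\phi^2\,T_\tau1_{Z\setminus B}\,d\m=o(\tau).
\]
Hence $\mathcal E(\phi)\le\int L(z,0^+)^2d\m$. The $L^2$-relaxation of the right hand side is $2\Ch$ by \cite{AGS1}, and $\mathcal E$ is lower semicontinuous. So $\mathcal E\le2\Ch$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove \eqref{BL}. It suffices to treat $\phi\in W^{1,2}$ with $|\phi|\le1$. Choose smooth representatives with $|\phi_i|\le1$. Fix $s<r_0<r_1<r_2<t<0$ with $r_j=r_0+j\delta$, and put $\tau=t-s$. For $s'\le s$, let $D_i(s')$ be the second difference of $r\mapsto P_{r,t}((P_{s',r}\phi_i)^2)$ at the points $r_j$. Since $\partial_{s'}P_{s',t}\phi_i=-P_{s',t}\Delta\phi_i$, the inequalities \eqref{convex} and \eqref{commute} give
\[
|\partial_{s'}P_{s',t}\phi_i|\le\frac{\sqrt n}{2\delta}\sqrt{D_i(s')}+e(s')
\]
at every point of $M_i$. By Lemma \ref{conj}(a), $|D_i(s')-D_i(s)|\le A|s'-s|$ with $A$ independent of $i$. By Proposition \ref{key} and \eqref{small}, $\int_{s-1}^se\,ds'\to0$ almost everywhere. Integrating over $s'\in[s-h,s]$ and passing to the limit, we get
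\[
\frac{|T_{\tau+h}\phi-T_\tau\phi|}h\le\frac{\sqrt n}{2\delta}\sqrt{D+Ah}.
\]
Here $D$ is the second difference of $\Lambda(a)=T_{\tau-a}((T_a\phi)^2)$ at the points $a=r_j-s$. Letting $h\to0$ shows that the $L^1$-valued function $\Lambda(a)-\frac2na^2(\Delta T_\tau\phi)^2$ is convex on $[0,\tau]$. By Lemma \ref{cheeger}, $\Lambda'(a)=-2T_{\tau-a}|\nabla T_a\phi|^2$. Comparing the derivatives at $a=0$ and $a=\tau$ gives \eqref{BL}.

Convexity also gives $V_\tau\phi\le2\tau T_\tau|\nabla\phi|^2$. So if $\phi\in W^{1,2}$ is bounded and $|\nabla\phi|\le1$, then $T_{2\tau}\phi$ is $1$-Lipschitz by Lemma \ref{space}(c). Letting $\tau\to0$ shows that $\phi$ has a $1$-Lipschitz representative, and truncation removes the boundedness assumption. Hence $(Z,d,\m)$ is $\RCD(0,n)$.

By Lemmas \ref{semigroup} and \ref{space}(a), the $1$-Wasserstein distance on $Z$ between $\nu_t$ and $\nu_{t-\tau}$ is at most $(2n+2)\sqrt\tau$. So $\nu_t$ converges as $t\uparrow0$, and by (F3) the limit is a Dirac mass $\delta_o$. For bounded Lipschitz $\phi$ we get
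\[
\int\phi\,d\nu_{-\tau}=\lim_{t\uparrow0}\int T_\tau\phi\,d\nu_t=T_\tau\phi(o).
\]
Thus $\nu_{-\tau}=p_\tau(o,\cdot)\m$.

This proves the convergence along the ultrafilter. Choose a subsequence along which it holds for all rational $t$. The limit along any ultrafilter on this subsequence depends continuously on $t$ and agrees with $(Z,d,\nu_t)$ for rational $t$. So the subsequence converges for every $t<0$. The last assertion of the theorem holds along every ultrafilter by Lemma \ref{space}, hence along the sequence.
\end{proof}

\section{Euclidean Behavior at Most Scales}

Fix $(y,t)$. For solutions $v,w$ of the heat equation on $[t-\tau,t]$, let $Q_\tau(v,w)$ be the covariance of $v_{t-\tau}$ and $w_{t-\tau}$ under $\nu_{y,t;t-\tau}$, divided by $2\tau$. By \eqref{convex}, $Q_\tau(v,v)$ is non-decreasing in $\tau$ and is at least $|\nabla v|^2(y,t)$. For $\xi\in T_yM$, let $\ell$ solve the heat equation with initial value $2\tau\nabla_\xi\log K(y,t;\cdot,t-\tau)$, where the derivative acts on $y$. Then $\nabla_\xi v(y,t)=Q_\tau(\ell,v)$, and so
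\[
I_\tau(\xi):=Q_\tau(\ell,\ell)=\sup_v\frac{(\nabla_\xi v)^2(y,t)}{Q_\tau(v,v)} .
\]
This quadratic form is the normalized Fisher information of the heat kernel. The last formula shows that $I_\tau(\xi)\le|\xi|^2$, as in \cite[Section 4]{B1}, and that $I_\tau$ is non-increasing in $\tau$. Its trace $\iota_\tau(y,t)\in[0,n]$ is therefore monotone and scale invariant. Unlike the entropy, it stays bounded under collapse.

\begin{proposition}\label{rigid}
In the setting of Section \ref{sec:main}, suppose that for some $t<0$ we have $\int(\iota_1-\iota_4)(\cdot,t)\,d\nu^i_t\to0$. Then $Z=\R^k$ for some $0\le k\le n$, and $\m$ is a multiple of Lebesgue measure.
\end{proposition}

\begin{proof}
By the splitting theorem \cite{Gi}, $Z=\R^k\times Z'$ as a metric measure space, where $Z'$ contains no line. A harmonic function on $Z$ whose gradient has constant non-zero length is a multiple of the coordinate of an $\R$-factor \cite[Section 1]{ABS}. It is therefore a function on $\R^k$.

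Let $\phi=\lim\phi_i$ be a bounded function on $Z'$, and let $v_i=P_{t-4,\cdot}\,\phi_i$. Almost every $y\in\Omega_t$ satisfies $(\iota_1-\iota_4)(y_i,t)\to0$. We claim that $|\nabla v_i|(y_i,t)\to0$ for each such $y$.

Put $z=\pi y$. Let $\xi_i$ be unit vectors at $(y_i,t)$, and let $\ell^i$ be the corresponding solutions for $\tau=4$. Since $\nabla_{\xi_i}\ell^i=I_4(\xi_i)$, the non-negative form $B=Q_4-Q_1$ satisfies
\begin{equation}\label{pinch}
B(\ell^i,\ell^i)\le I_4(\xi_i)-\frac{I_4(\xi_i)^2}{I_1(\xi_i)}\le I_1(\xi_i)-I_4(\xi_i)\to0 .
\end{equation}
By (F3), the initial values of $\ell^i$ are bounded in $L^4(\nu_{y_i,t;t-4})$. So they are approximated in $L^2$ by their truncations, uniformly in $i$. By Lemmas \ref{positive} and \ref{space}(b), the limits $\ell_a=\lim\ell^i_{t-4+a}$, $0<a<4$, lie in $L^2(Z,p_{4-a}(z,\cdot)\m)$ and satisfy $\ell_b=T_{b-a}\ell_a$, and their second moments pass to the limit. The function $\Lambda(a)=T_{4-a}(\ell_a^2)(z)$ is a limit of convex functions on $[0,4]$. By \eqref{pinch}, their slopes over $[0,4]$ and over $[3,4]$ agree in the limit. So $\Lambda$ is affine.

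Approximate $\ell_1$ in $L^2(p_3(z,\cdot)\m)$ by Lipschitz functions $\psi$ with bounded support. Put $\psi_a=T_{a-1}\psi$ and $\Lambda_\psi(a)=T_{4-a}(\psi_a^2)(z)$. The convex functions $\Lambda_\psi$ converge to $\Lambda$. So for $1<a<b<4$,
\[
\tfrac12\big(\Lambda_\psi'(b)-\Lambda_\psi'(a)\big)=T_{4-b}\big[T_{b-a}|\nabla\psi_a|^2-|\nabla\psi_b|^2\big](z)\to0 .
\]
The bracket is at least $\frac2n(b-a)(\Delta\psi_b)^2$ by \eqref{BL}. It is also at least $V_{b-a}|\nabla\psi_a|$, by Savar\'e's estimate $|\nabla T_\tau\psi|\le T_\tau|\nabla\psi|$ \cite{Sa}. The inequality $2\tau|\nabla T_\tau\psi|^2\le T_\tau(\psi^2)$, applied to differences, shows that $\psi_3\to\ell_3$ in $W^{1,2}(p_1(z,\cdot)\m)$. The heat kernel is continuous and positive. Taking $(a,b)=(2,3)$ and $(3,\frac72)$, we conclude that $\ell_3$ is harmonic and that $|\nabla\ell_3|$ is constant. Thus $\ell_3$ is a function on $\R^k$.

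Now $\nabla_{\xi_i}v_i=Q_1(\ell^i,v_i)+B(\ell^i,v_i)$. The second term tends to zero by \eqref{pinch} and the Cauchy-Schwarz inequality. The first tends to half the covariance of $\ell_3$ and $T_3\phi$ under $p_1(z,\cdot)\m$. This is a product measure, and $T_3\phi$ is a function on $Z'$, so the covariance vanishes. The claim follows.

The gradients $|\nabla v_i|(\cdot,t)$ are uniformly bounded, so they tend to zero in $L^2(\nu^i_t)$. By \eqref{poincare}, $T_4\phi$ is constant. This holds for every bounded $\phi$ on $Z'$. Since the heat semigroup is injective on $L^2(Z')$, the space $Z'$ is a point.
\end{proof}

The count of bad scales now follows the quantitative differentiation scheme of Cheeger-Naber \cite{CN}.

\begin{proof}[Proof of Theorem \ref{euclid}]
For $t\in[-1,0)$ and $r^2\le\frac18$, put
\[
D_r(x,t)=r^{-2}\int_{t-2r^2}^{t-r^2}\int(\iota_{r^2}-\iota_{4r^2})(\cdot,s)\,d\nu_{x,t;s}\,ds .
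\]
There is $\delta=\delta(n,\epsilon)\in(0,\frac18]$ such that $(x,t)$ is $\epsilon$-Euclidean at scale $r$ whenever
\[
r^2\le\delta,\qquad r^2R(x,t)\le\delta,\qquad D_r(x,t)\le\delta .
\]
Indeed, a sequence of counterexamples with $\delta\to0$ satisfies the hypotheses of Theorem \ref{main} after parabolic rescaling. A subsequence satisfies the hypothesis of Proposition \ref{rigid} at almost every time in $[-2,-1]$, which gives a contradiction.

It remains to count the scales $r=2^{-j}$ at which one of the three conditions fails. Write $\mu_t=\nu_{x_0,0;t}$. The first condition fails at most $\log(1/\delta)$ times. The second fails at most $\log(1+\rho/\delta)$ times, where $\rho=R+n/2$. By Lemma \ref{conj}(b) and Jensen's inequality, the $\mu_t$-average of this number is at most $\log(1+n/(\delta|t|))$, which is integrable in $t$. For the third, the reproduction formula and a telescoping sum give
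\[
\sum_{r=2^{-j}\le\sqrt\delta}\ \int_{-1}^0\int D_r\,d\mu_t\,dt\le\int_{-3/2}^0\int\sum_r(\iota_{r^2}-\iota_{4r^2})\,d\mu_s\,ds\le\frac{3n}2 .
\]
So these scales contribute at most $3n/(2\delta)$.
\end{proof}

\section{Bounded Scalar Curvature and Singular Fibres}

Suppose that $|R|\le1$ and take $\kappa=1$. Applying Lemma \ref{drift} and (F2) to $d_s(x,\cdot)$ gives, for $0<\tau\le1$ and $a\ge0$,
\begin{equation}\label{gauss}
\nu_{x,s+\tau;s}\big\{d_s(x,\cdot)\ge(2n+4)\sqrt\tau+a\big\}\le e^{-a^2/4\tau}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{bounded}(a)]
Constants depend only on $n$ and $\alpha$. Let $h=|t-s|$. We prove $\bar d_s^{\,\alpha}\le\bar d_t^{\,\alpha}+Ch^\alpha$, for either order of $s$ and $t$. We may assume $h\le c^2$, where $c>0$ is a small constant. Assume for now that $s+h\le0$.

Let $h/c\le r\le\sqrt h$, and put $\mu_x^\sigma=\nu_{x,s+\sigma;s}$ for $\sigma\in[r^2/2,r^2]$. Integrating \eqref{shift} in time gives, for every $x$ and every $t'\le0$ with $|t'-s|\le2h$,
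\begin{equation}\label{tv}
\frac2{r^2}\int_{r^2/2}^{r^2}\big\|\mu_x^\sigma-\nu_{x,t';t'-\sigma}\big\|\,d\sigma\le\frac{Ch}r .
\end{equation}
If $d_{t'}(x,y)\le r/2$, then $\|\nu_{x,t';t'-\sigma}-\nu_{y,t';t'-\sigma}\|\le\frac12$ by \eqref{poincare}. For small $c$, \eqref{tv} then provides a $\sigma$ with $\|\mu^\sigma_x-\mu^\sigma_y\|\le1$. These two measures share mass at least $\frac12$, so $d_s(x,y)\le Cr$ by \eqref{gauss}. Subdividing a $g_{t'}$-geodesic, we obtain
\begin{equation}\label{coarse}
d_s\le C(d_{t'}+r).
\end{equation}

We now improve the constant. Put $\tilde\mu^\sigma_x=\nu_{x,t;t-\sigma}$. By \eqref{gauss}, and \eqref{coarse} with $t'=t-\sigma$, the function $d_s(x,\cdot)$ has $L^p$-norm at most $C_pr$ under both $\mu^\sigma_x$ and $\tilde\mu^\sigma_x$, for every $p<\infty$. Let $\phi$ be $1$-Lipschitz for $g_s$. Its variance under $\mu_x^\sigma$ is at most $2\sigma$. By H\"older's inequality,
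\[
V_{t-\sigma,t}\phi(x)\le2\sigma+Cr^2\|\mu^\sigma_x-\tilde\mu^\sigma_x\|^{2\alpha}.
\]
Let $w$ be the average of $P_{t-\sigma,t}\phi$ over $\sigma\in[r^2/2,r^2]$. Then $|w-\phi|\le Cr$. By \eqref{poincare} and \eqref{tv}, $|\nabla w|_{g_t}\le1+C(h/r)^{2\alpha}$. Taking for $\phi$ a distance function gives
\[
d_s\le\big(1+C(h/r)^{2\alpha}\big)d_t+Cr .
\]
Consider two points with $d=d_t(x,y)\le1$. If $d\ge h/c^2$, take $r=\sqrt{dh}$ to get $d_s\le d\,(1+C(h/d)^\alpha)$. Otherwise take $r=h/c$ to get $d_s\le Ch$. In both cases $d_s^\alpha\le d^\alpha+Ch^\alpha$. If $d>1$ there is nothing to prove.

The assumption $s+h\le0$ is automatic when $s\le t$. When $s>t$, apply the result to consecutive terms of $s_k=s-2^{-k}h$, and sum the geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}(b)]
It suffices to show that any sequence of such spaces with $r_i\to0$ subconverges to an $\RCD(0,n)$ space. Rescale the flows by $r_i^{-2}$ and move the given times to $0$. Then Section \ref{sec:main} applies, and $\sup|R|\to0$. For fixed $t<0$, the ratio of the volume measures at times $t$ and $0$ tends to $1$ uniformly. By part (a), $d^i_t-d^i_0\to0$ uniformly on bounded sets. So we may work at time $-1$.

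By \eqref{gauss}, every sequence $y_i$ at bounded distance from $x_i$ is finite at all negative times. Also, for $0<\tau<1$ the measure $\nu_{y_i,-1+\tau;-1}$ gives mass at least $\frac12$ to $B(y_i,C\sqrt\tau)$. By Lemma \ref{positive}, the limit of these balls has positive $\nu_{-1}$-measure. So the whole pointed metric ultralimit is $Z$. Since $Z$ is proper, we have pointed Gromov-Hausdorff convergence.

It remains to show that $\m^i_{-1}\to\m$ on bounded sets, where the masses are bounded by \eqref{growth}. By the definition of $\m$, we need only exclude a part of the limit which is singular with respect to $\nu_{-1}$. Let $0\le\phi_i\le1$ be supported in $B(x_i,L)$, with $\int\phi_i\,d\nu^i_{-1}\to0$. Put $v_i=P_{-1,-7/8}\phi_i$. By Lemma \ref{positive}, $v_i\to0$ uniformly on bounded sets. By \eqref{gauss}, $v_i\le C(n,L)e^{-d^i_{-1}(x_i,\cdot)^2}$. Since $\sup|R|\to0$, the bound \eqref{growth} gives
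\[
\int\phi_i\,d\m^i_{-1}=(1+o(1))\int v_i\,d\m^i_{-1}\to0 .
\]
Thus the measures converge. Normalizing the volume of the unit ball only multiplies $\m$ by a positive constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kahler}]
The metrics $\tilde\omega_s=(1+s)\omega_{\log(1+s)}$ form a Ricci flow, up to a constant factor in time. By \cite{ST3}, their scalar curvature satisfies $|R|\le C/(1+s)$. Multiply the metrics and the time by $A/(1+s_0)$, where $A$ is a fixed large constant. For every $s_0\ge1$, a final portion of the flow up to time $s_0$ then satisfies the hypotheses of Theorem \ref{bounded}. Parts (i) and (iii) follow from parts (b) and (a) of that theorem. Part (ii) follows from the subconvergence just proved, because $\RCD(0,n)$ spaces satisfy the Bishop-Gromov inequality and their metric spheres have measure zero.
\end{proof}

\section{Remarks}

In Theorem \ref{main}, the condition $\RCD(0,n)$ cannot be replaced by Ricci-flatness of the regular part, in contrast with the non-collapsed case. Every pointed limit of closed Ricci-flat $n$-manifolds occurs as a space $Z$. This includes the limits of collapsing elliptic K3 surfaces found by Gross-Wilson \cite{GW}, which are positively curved on an open set.

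We do not prove a pointwise bound on the Ricci curvature of \eqref{KRF} near the singular fibres. Corollary \ref{kahler} gives the conclusion that such a bound would give for blow-up limits. In particular, the splitting theorem and the rectifiability theory of $\RCD$ spaces \cite{Gi,MN} apply to all of them. We also do not prove that these limits are unique or smooth on a dense open set.

Semi-ampleness enters only through the scalar curvature bound of \cite{ST3}. If $K_X$ is only assumed to be nef, Theorems \ref{main} and \ref{euclid} still apply to the rescaled pieces of \eqref{KRF} used above, with constants independent of $X$, of the initial metric and of time.

\begin{thebibliography}{AGS2}

\bibitem[AGS1]{AGS1} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. \textbf{29} (2013), 969--996.

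\bibitem[AGS2]{AGS2} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry-\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. \textbf{43} (2015), 339--404.

\bibitem[ABS]{ABS} G. Antonelli, E. Bru\`e and D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces \textbf{7} (2019), 158--178.

\bibitem[B1]{B0} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. \textbf{188} (2018), 753--831.

\bibitem[B2]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[B3]{B2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. \textbf{233} (2023), 1121--1277.

\bibitem[B4]{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

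\bibitem[BZ]{BZ} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. \textbf{319} (2017), 396--450.

\bibitem[Ca]{Ca} X. Cao, \emph{Differential Harnack estimates for backward heat equations with potentials under the Ricci flow}, J. Funct. Anal. \textbf{255} (2008), 1024--1038.

\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013), 321--339.

\bibitem[CW]{CW} X. Chen and B. Wang, \emph{Space of Ricci flows (II), Part B: Weak compactness of the flows}, J. Differential Geom. \textbf{116} (2020), 1--123.

\bibitem[EKS]{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. \textbf{201} (2015), 993--1071.

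\bibitem[FZ]{FZ} F. T.-H. Fong and Z. Zhang, \emph{The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity}, J. Reine Angew. Math. \textbf{703} (2015), 95--113.

\bibitem[Gi]{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000), 475--546.

\bibitem[HLT]{HLT} H.-J. Hein, M.-C. Lee and V. Tosatti, \emph{Collapsing immortal K\"ahler-Ricci flows}, Forum Math. Pi \textbf{13} (2025).

\bibitem[HN]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. \textbf{67} (2014), 1543--1561.

\bibitem[JS]{JS} W. Jian and J. Song, \emph{Diameter estimates for long-time solutions of the K\"ahler-Ricci flow}, Geom. Funct. Anal. \textbf{32} (2022), 1335--1356.

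\bibitem[KS]{KS} E. Kopfer and K.-T. Sturm, \emph{Heat flow on time-dependent metric measure spaces and super-Ricci flows}, Comm. Pure Appl. Math. \textbf{71} (2018), 2500--2608.

\bibitem[KZ]{KZ} S. Kuang and Q. S. Zhang, \emph{A gradient estimate for all positive solutions of the conjugate heat equation under Ricci flow}, J. Funct. Anal. \textbf{255} (2008), 1008--1023.

\bibitem[LTZ]{LTZ} M.-C. Lee, V. Tosatti and J. Zhang, \emph{Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.

\bibitem[Lo]{Lo} P. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211} (1975), 113--122.

\bibitem[MN]{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. \textbf{21} (2019), 1809--1854.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

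\bibitem[Sa]{Sa} G. Savar\'e, \emph{Self-improvement of the Bakry-\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1641--1661.

\bibitem[ST1]{ST1} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. \textbf{170} (2007), 609--653.

\bibitem[ST2]{ST2} J. Song and G. Tian, \emph{Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. \textbf{25} (2012), 303--353.

\bibitem[ST3]{ST3} J. Song and G. Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. \textbf{138} (2016), 683--695.

\bibitem[TZ]{TZ} G. Tian and Z. L. Zhang, \emph{Relative volume comparison of Ricci flow}, Sci. China Math. \textbf{64} (2021), 1937--1950.

\bibitem[TWY]{TWY} V. Tosatti, B. Weinkove and X. Yang, \emph{The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. \textbf{140} (2018), 653--698.

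\bibitem[Zh]{Zh} Q. S. Zhang, \emph{Some gradient estimates for the heat equation on domains and for an equation by Perelman}, Int. Math. Res. Not. (2006), Art. ID 92314.

\bibitem[ZZ]{ZZ} Q. S. Zhang and M. Zhu, \emph{Li-Yau gradient bounds on compact manifolds under nearly optimal curvature conditions}, J. Funct. Anal. \textbf{275} (2018), 478--515.

\end{thebibliography}
\end{document}
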